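# Threshold Degree and Sign-Rank of Depth-Three Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\delta>0$ we construct polynomial-size depth-three circuits with threshold degree at least $n^{1-\delta}$ and sign-rank at least $2^{n^{1-\delta}}$. The best previous exponent at depth three was $1/2$, and exponent $1-\delta$ was known only at depth $\Theta(1/\delta)$. At quasipolynomial size we obtain linear bounds: depth-three circuits with threshold degree $(\frac12-o(1))n$ and sign-rank $2^{(\frac12-o(1))n}$, and DNFs with approximate degree $(\frac12-o(1))n$. The linear bounds also hold at constant depth and size $n^{(\log n)^\varepsilon}$, and at polynomial size and depth $O(\log\log\log n)$.

## 1. Introduction

The *approximate degree* $\widetilde{\deg}(f)$ of $f:\{0,1\}^n\to\{0,1\}$ is the least degree of a real polynomial within $1/3$ of $f$ at every input. The *threshold degree* $\deg_\pm(f)\le\widetilde{\deg}(f)$ is the least degree of a polynomial that is positive on $f^{-1}(1)$ and negative on $f^{-1}(0)$. The *sign-rank* $\operatorname{rk}_\pm(F)$ of $F:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ is the least rank of a real matrix that is positive where $F=1$ and negative where $F=0$. Circuits have AND and OR gates of unbounded fan-in, with literals as inputs.

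How hard can shallow circuits be for polynomials? The AND-OR tree was long the test case. Its approximate degree was determined in [BT13, She13], and Kretschmer [Kre19] gave a short, nearly tight proof by symmetrization. Pednekar and Podder [PP26] have since proved that approximate degree is multiplicative under composition of total functions. For general polynomial-size circuits, the main lower bounds are as follows.

| Measure | Depth | Lower bound | Source |
|---|---|---|---|
| approximate degree | $O_\delta(1)$ | $\Omega(n^{1-\delta})$ | Bun–Thaler [BT17] |
| approximate degree | 2 | $\Omega(n^{1-\delta})$ | Sherstov [She22] |
| threshold degree | 2 | $\Omega(n^{1/3})$ | Minsky–Papert [MP69] |
| threshold degree | 3 | $\tilde\Omega(n^{1/2})$ | Bun–Thaler [BT18b] |
| threshold degree | $k$ | $\tilde\Omega(n^{(k-1)/(k+1)})$ | Sherstov–Wu [SW19] |
| sign-rank | 3 | $\exp\Omega(n^{1/3})$ | Razborov–Sherstov [RS10] |
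| sign-rank | $3k$ | $\exp\tilde\Omega(n^{k/(k+1)})$ | Sherstov–Wu [SW19] |

These results leave two gaps. At depth three, the exponent for threshold degree and sign-rank could be anywhere between $1/2$ and $1$. And, to my knowledge, no linear lower bound on $\widetilde{\deg}$, $\deg_\pm$ or $\log\operatorname{rk}_\pm$ was known at any constant depth, even for quasipolynomial size. We close the first gap, and we close the second for slightly superpolynomial size.

**Theorem 1.** For every $\delta\in(0,1)$ and all large $n$:

1. Some monotone depth-three circuit of size $n^{O_\delta(1)}$ and bottom fan-in $O_\delta(1)$ computes a function $f$ with $\deg_\pm(f)\ge n^{1-\delta}$.
2. Some depth-three circuit of size $n^{O_\delta(1)}$ and bottom fan-in $O_\delta(\log n)$ computes a function $F$ with $\operatorname{rk}_\pm(F)\ge 2^{n^{1-\delta}}$.

**Theorem 2.** Each of the following circuit classes contains functions $f$ and $F$ with
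$$\deg_\pm(f)\ge\left(\tfrac12-o(1)\right)n,\qquad \operatorname{rk}_\pm(F)\ge 2^{(\frac12-o(1))n}.$$

- (a) Depth three, size $2^{\operatorname{polylog} n}$, and bottom fan-in $\operatorname{polylog} n$.
- (b) Depth $O(\log(2/\varepsilon))$ and size $n^{(\log n)^\varepsilon}$, for any fixed $\varepsilon\in(0,1)$.
- (c) Depth $O(\log\log\log n)$ and polynomial size.

Moreover, some DNF of width $\operatorname{polylog} n$ has approximate degree at least $(\frac12-o(1))n$.

**Tightness.** The depth in Theorem 1 is optimal. Polynomial-size depth-two circuits have threshold degree $\tilde O(n^{1/3})$ [KS04] and polynomial sign-rank. With constant bottom fan-in $k$, the exponent cannot reach $1$, because width-$k$ DNFs have approximate degree $O_k(n^{k/(k+1)})$ [She20]. The bounds in Theorem 2 asymptotically match the threshold degree of a random function [OS08] and the exponent in Forster's bound for inner product [For02].

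**Consequences.** The following are immediate from standard characterizations.

- The second level of the communication polynomial hierarchy [BFS86] contains a function with unbounded-error communication complexity at least $(\frac12-o(1))n$, by Theorem 2(a) and [PS86]. This separation is optimal up to a factor of $2+o(1)$.
- Polynomial-size depth-three circuits can have discrepancy $2^{-\Omega(n^{1-\delta})}$, by Theorem 1 and [PS86, Kla07]. This is a near-maximal form of the "chasm at depth three" proposed in [BT18a].
- Any feature map that represents all depth-three circuits of size $n^{C_\delta}$ as halfspaces needs dimension at least $2^{n^{1-\delta}}$. The recent learning algorithm of [CFPS26] for this class runs in time $2^{n-\Omega(n)}$.
- A function can have polylogarithmic nondeterministic communication complexity and quantum communication complexity $\Omega(n)$, by the DNF in Theorem 2 and the pattern matrix method [She11].

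**What is not proved.** A linear bound for circuits that have both polynomial size and constant depth remains open. Also, our circuits come from the probabilistic method, whereas those in the table are explicit.

**Method.** As in [BT17, SW19, She22], we repeatedly amplify hardness and compress the resulting sparse input. Our step hides each symbol in a random multiset and stores all the multisets in a variant of a Bloom filter [Blo70]. It raises the ratio of length to degree to the power $40/41$. It costs only absolute constant factors in length, DNF width and error tolerance, so it can be repeated $\Theta(\log\log n)$ times.

Decoding uses only DNFs, which compose to DNFs, so the depth does not grow. Decoding also tolerates errors. This lets us add noise, which turns approximate indistinguishability into an exact threshold-degree bound.

We use the language of bounded indistinguishability [BIVW16] and the smooth dual witnesses of [RS10]. The generating-function treatment of subsampling in Section 3 is in the spirit of lower bounds for population recovery [PSW17, DOS20].

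## 2. Preliminaries

Logarithms are base two, and implicit constants are absolute unless subscripted. If $X$ is a sum of independent indicators with mean at most $\mu$, then for real $k>0$,
$$\Pr[X\ge k]\le(e\mu/k)^k,\quad\text{which is at most }2^{-k}\text{ when }k\ge6\mu. \tag{1}$$

For real $d>0$, a function on $\mathbb Z_q^N$ has *degree $<d$* if it is a linear combination of functions that each depend on fewer than $d$ coordinates. For $q=2$ this is the usual notion. The space of such functions has dimension at most $(Nq)^d$.

Sets $X_0,X_1\subseteq\mathbb Z_q^N$ are *$d$-inseparable* if no real function of degree $<d$ is positive on $X_1$ and negative on $X_0$. By the separating hyperplane theorem, this holds exactly when there are distributions $\mu_b$ on $X_b$ with $\mathbb E_{\mu_0}P=\mathbb E_{\mu_1}P$ for all $P$ of degree $<d$. We call $\mu_0,\mu_1$ *witnesses*.

Applying *$\theta$-noise* to a string replaces each coordinate, independently with probability $\theta$, by a uniform symbol.

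**Lemma 3.** Let $\nu$ be obtained by applying $\theta$-noise to any distribution on $\mathbb Z_q^N$. Every real $P$ of degree $<d$ satisfies
$$\|P\|_\infty\le(Nq^2/\theta)^d\,\mathbb E_\nu|P|.$$

*Proof.* By averaging, assume that the noise is applied to a fixed string. Then $\nu$ is a product measure whose marginals give every symbol mass at least $\theta/q$. For each marginal choose an orthonormal basis containing the constant $1$. Its elements are bounded by $(q/\theta)^{1/2}$.

The function $P$ is a combination of at most $(Nq)^d$ product basis functions, each bounded by $(q/\theta)^{d/2}$. By orthonormality, each coefficient has absolute value at most $(q/\theta)^{d/2}\,\mathbb E_\nu|P|$. ∎

### List vectors

A *list vector* is a tuple $\xi=(\xi_1,\dots,\xi_N)$ of subsets of $\mathbb Z_q$. Its *bits* are the $Nq$ indicators $[a\in\xi_u]$.

For $x\in\mathbb Z_q^N$, let $\mathcal N(x,\Delta)$ be the set of list vectors obtainable from $(\{x_1\},\dots,\{x_N\})$ at total cost at most $\Delta$ by the following operation:

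> Replace one list by a sumset $A_1+A_2+A_3$, at cost $1+|A_1|+|A_2|+|A_3|$.

The sets $A_i\subseteq\mathbb Z_q$ may be empty. Put $\mathcal N(X,\Delta)=\bigcup_{x\in X}\mathcal N(x,\Delta)$. We use three properties.

- **(N1)** If $x,x'$ differ in at most $h$ coordinates, then $\mathcal N(x',\Delta)\subseteq\mathcal N(x,\Delta+4h)$.
- **(N2)** A replacement of cost $c$ produces a list of size at most $c^3$.
- **(N3)** For $0<\Delta\le N$, we have $|\mathcal N(x,\Delta)|\le(4eqN/\Delta)^\Delta$.

The first two are immediate. For (N3), the replacements are described by a subset of size at most $\Delta$ of a universe of size $N(3q+1)\le 4qN$. A universe of size $K\ge\Delta$ has at most $(eK/\Delta)^\Delta$ such subsets.

## 3. Hiding a symbol in a multiset

In this section and the next, $B$ is a sufficiently large integer, $2\le q\le B^9$, and
$$R=B^{38},\qquad G=B^2,\qquad \rho=1+\frac1{4R}.$$

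Let $\Theta=\{1,2,3\}\times\mathbb Z_q$ be the set of *types*. A multiset of types is a vector $t\in\mathbb Z_{\ge0}^\Theta$, and $|t|$ denotes its size. It is *clean for $v$* if it consists of exactly three elements $(1,a_1),(2,a_2),(3,a_3)$ with $a_1+a_2+a_3=v$. *Thinning* at rates $(p_\tau)$ keeps each copy of each type $\tau$ independently with probability $p_\tau$.

**Lemma 4.** There are distributions $\lambda_v$ on multisets, for $v\in\mathbb Z_q$, such that:

- (a) A sample from $\lambda_v$ always contains at most three distinct types, and it is clean for $v$ with probability at least $1-1/B$.
- (b) $\mathbb E_{t\sim\lambda_v}\,\rho^{|t|}\le\rho^4$.
- (c) After thinning at any common rates $p_\tau\le1/(4R)$, any two of the $\lambda_v$ are within $2^{-G}$ in $\ell_1$ distance.

*Proof.* Identify a signed measure on multisets with its generating series $H=\sum_tH_tz^t$ in variables $(z_\tau)_{\tau\in\Theta}$. The norms $\|H\|_\rho=\sum_t|H_t|\rho^{|t|}$ and $\|H\|_1=\sum_t|H_t|$ are submultiplicative. Thinning is the substitution $z_\tau\mapsto1+p_\tau(z_\tau-1)$. It is linear and multiplicative, and it does not increase $\|\cdot\|_1$.

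*A univariate series.* Define
$$h(z)=\frac{R(1-z)}{1+R(1-z)},\qquad g(z)=(z-1)\bigl(1-h(z)^G\bigr).$$
Since $(z-1)(1-h)=-h/R$, we have $g=-(h+h^2+\dots+h^G)/R$.

Let $\sigma=1+1/(2R)$. For $|z|\le\sigma$, the real part of $R(1-z)$ is at least $-1/2$. Hence $h$ is analytic on this disc with $|h|\le1$, and so $|g|\le G/R$ there. Parseval's identity gives $\sum_jg_j^2\sigma^{2j}\le(G/R)^2$. By Cauchy–Schwarz,
$$\|g\|_\rho\le\frac GR\Bigl(1-\frac{\rho^2}{\sigma^2}\Bigr)^{-1/2}\le\frac GR\sqrt{4R+2}\le3B^{-17}.$$

*The distributions.* Let $\mathbb E_v$ denote the average over triples with $a_1+a_2+a_3=v$. Set
$$\pi_v=\mathbb E_v\prod_{i=1}^3z_{i,a_i},\qquad K_v=\mathbb E_v\prod_{i=1}^3g(z_{i,a_i}),\qquad A=\sum_{w\in\mathbb Z_q}|K_w|,$$
where the absolute value is taken coefficientwise. Both $\|K_v\|_\rho$ and $\|A\|_\rho$ are at most
$$q(3B^{-17})^3\le\alpha:=27B^{-42}.$$
Define
$$\lambda_v=\frac{\pi_v-K_v+A}{1+\|A\|_1}.$$
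Its coefficients are nonnegative. They sum to $1$, because $g(1)=0$.

Every monomial of $\lambda_v$ involves at most three variables, and $\lambda_v\ge\pi_v/(1+\alpha)$ coefficientwise. This proves (a). For (b), we have $\|\lambda_v\|_\rho\le\rho^3+2\alpha\le\rho^4$.

For (c), write $z_{i,a_i}=1+(z_{i,a_i}-1)$ and expand $\pi_v$. Any two of the $a_i$ are uniform and independent, so only the term containing all three factors $z_{i,a_i}-1$ depends on $v$. Thus $\lambda_v$ is a series independent of $v$, plus
$$\frac1{1+\|A\|_1}\,\mathbb E_v\Bigl[\prod_i(z_{i,a_i}-1)-\prod_ig(z_{i,a_i})\Bigr]. \tag{2}$$

Thinning at rate $p\le1/(4R)$ turns $h$ into $pR(1-z)$ times $1/(1+pR(1-z))$. The second factor is the generating function of a geometric distribution. So the thinned $h$ has $\ell_1$ norm at most $2pR\le1/2$.

It follows that $(z-1)-g=(z-1)h^G$ has norm at most $2^{-G}/(2R)$ after thinning. The thinned $z-1$ and $g$ have norm at most $1$. By telescoping, (2) has norm at most $3\cdot2^{-G}/(2R)$ after thinning, which proves (c). ∎

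## 4. The amplification step

**Proposition 5.** Let $B$ be a sufficiently large integer, and suppose that
$$B^{40}\le N\le2^{\sqrt B},\qquad 2\le q\le B^9,\qquad N/\sqrt B\le\Delta\le N.$$
Put
$$N'=1800B\lceil N/B\rceil,\quad q'=B^8,\quad\Delta'=\frac{\Delta}{40},\quad d=\frac N{B^{41}},\quad d'=\frac{N'}{B^{40}}.$$
Let $X_0,X_1\subseteq\mathbb Z_q^N$ be $d$-inseparable. Then there are $d'$-inseparable sets $Y_0,Y_1\subseteq\mathbb Z_{q'}^{N'}$ and a map $\mathrm{Dec}$, from length-$N'$ list vectors over $\mathbb Z_{q'}$ to length-$N$ list vectors over $\mathbb Z_q$, such that:

1. $\mathrm{Dec}(\mathcal N(Y_b,\Delta'))\subseteq\mathcal N(X_b,\Delta)$ for $b=0,1$.
2. Every output bit of $\mathrm{Dec}$ is a monotone DNF in its input bits, with width at most $180$ and $B^{O(1)}$ terms.

The proof occupies the rest of this section. Note that $N\le N'\le3600N$, that $d'\ge1$, and that $Gd=\Omega(Bd')$.

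### 4.1 Construction

Divide the $N'$ output coordinates, called *slots*, into $L=\lceil N/B\rceil$ *buckets* of $s=1800B$ slots each.

An *item* is a pair $(u,\tau)\in[N]\times\Theta$. Each item has its own $m=8RG=8B^{40}$ *keys*, and each key has its own $60$ *balls*. A random *table* assigns to each ball, independently and uniformly, a bucket in $[L]$ and a *tag* in $\mathbb Z_{q'}$. We will eventually fix the table.

**Encoding.** The random string $\mathrm{Enc}(x)\in\mathbb Z_{q'}^{N'}$ is generated as follows.

1. Independently for each $u$, draw $t_u\sim\lambda_{x_u}$. The item $(u,\tau)$ is *active* if $\tau$ occurs in $t_u$.
2. Each copy of $\tau$ in $t_u$ independently selects a uniform key of $(u,\tau)$. A key is *active* if it is selected at least once.
3. Each bucket writes in its slots the tags of the balls of active keys that the table assigns to it, using a fixed order on the balls. It discards all balls after the first $s$ and fills unused slots with $0$.

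Steps 1 and 2 do not depend on the table.

**Decoding.** Given a list vector $\xi$, let $U_\beta$ be the union of the lists in bucket $\beta$. A key is *accepted* if, for each of its balls, the ball's tag lies in $U_\beta$ for the ball's bucket $\beta$. An item is *accepted* if one of its keys is. Set
$$\mathrm{Dec}(\xi)_u=A_{u,1}+A_{u,2}+A_{u,3},\qquad A_{u,i}=\{a:(u,(i,a))\text{ is accepted}\}.$$

To certify that $v\in\mathrm{Dec}(\xi)_u$, one chooses three summands, a key for each summand, and a slot for each of the $180$ balls. This is a monotone DNF of width at most $180$ with at most $q^2m^3s^{180}$ terms, proving part 2.

### 4.2 Small sets of slots

**Claim A.** With probability at least $0.9$, the table has the following property. For every complex-valued $\varphi$ with $|\varphi|\le1$ that depends on fewer than $d'$ slots, the function $x\mapsto\mathbb E\,\varphi(\mathrm{Enc}(x))$ is uniformly within $\exp(-\Omega(Bd'))$ of a function of degree $<d$.

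*Proof.* Fix a set $W$ of fewer than $d'$ buckets. Call a key *visible* if one of its balls is assigned to $W$. Call $u$ *exposed* if some item $(u,\tau)$ has more than $m/(4R)=2G$ visible keys.

Keys are visible independently, each with probability at most $60d'/L=O(B^{-39})$. An item therefore has $O(B)$ visible keys in expectation. By (1), each $u$ is exposed with probability at most $3q\,2^{-2G}\le2^{-G}$, and these events are independent.

Since $N2^{-G}\le2^{-G/2}$, the probability that at least $d/2$ coordinates are exposed is at most
$$(N2^{-G})^{\lceil d/2\rceil}\le2^{-Gd/4}=\exp(-\Omega(Bd')).$$
There are at most $N^{d'}\le2^{\sqrt B\,d'}$ choices of $W$. So with probability at least $0.9$, every $W$ exposes fewer than $d/2$ coordinates. Fix such a table.

Given $\varphi$, let $W$ be the set of buckets containing the slots it reads. The value $\varphi(\mathrm{Enc}(x))$ is determined by the set of active visible keys. Let $\omega_{u,v}$ be the distribution of the set of active visible keys belonging to $u$ when $x_u=v$. Then $\mathbb E\,\varphi(\mathrm{Enc}(x))$ is the integral of a fixed function, bounded by $1$, against $\bigotimes_u\omega_{u,x_u}$.

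Suppose that $u$ is not exposed. To sample from $\omega_{u,v}$, thin $\lambda_v$ at rates equal to the fractions of visible keys, and let each surviving copy select a uniform visible key of its item. The rates are at most $1/(4R)$, and the selection rule does not depend on $v$. By Lemma 4(c),
$$\|\omega_{u,v}-\omega_{u,0}\|_1\le2^{-G}.$$

For every unexposed $u$, write $\omega_{u,x_u}=\omega_{u,0}+(\omega_{u,x_u}-\omega_{u,0})$, and expand the tensor product. A term with fewer than $d/2$ difference factors depends on fewer than $d$ coordinates of $x$, including the exposed ones. The remaining terms contribute at most
$$\sum_{j\ge d/2}(N2^{-G})^j\le2\cdot2^{-Gd/4}=\exp(-\Omega(Bd')).\qquad∎$$

### 4.3 Robust decoding

**Claim B.** Let $\Delta_*=\Delta/20$. For every fixed $x$, with probability $1-\exp(-\Omega(Bd'))$ over the table and $y=\mathrm{Enc}(x)$,
$$\mathrm{Dec}(\mathcal N(y,\Delta_*))\subseteq\mathcal N(x,\Delta).$$

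*Proof.* Recall that $\Delta_*\ge N/(20\sqrt B)$. We show that four events hold with the required probability.

*(i) At most $5N$ keys are active.* By Lemma 4(b) and Markov's inequality,
$$\Pr\Bigl[\sum_u|t_u|>5N\Bigr]\le\rho^{-N}=\exp(-\Omega(N/B^{38})).$$

*(ii) At most $\Delta_*$ of the $t_u$ fail to be clean for $x_u$.* The expected number is at most $N/B$. By (1), this event fails with probability at most $2^{-\Delta_*}$.

*(iii) At most $\Delta_*$ balls are discarded.* Condition on a set of active keys satisfying (i). Their at most $300N$ balls go to independent uniform buckets, with expected load at most $300B=s/6$ per bucket. A ball is discarded only if at least $s$ others share its bucket. By (1), the expected number discarded is at most $300N\,2^{-s}\le\Delta_*/2$.

Moving one ball changes the number discarded by at most $1$. McDiarmid's inequality bounds the failure probability by $\exp(-\Omega(\Delta_*^2/N))=\exp(-\Omega(N/B))$.

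*(iv) For every $\xi\in\mathcal N(y,\Delta_*)$, at most $\Delta_*$ inactive items are accepted.* Condition on steps 1 and 2 and on the table entries of the active keys. This determines $y$. The table entries of the inactive items remain independent and uniform.

Fix $\xi\in\mathcal N(y,\Delta_*)$, together with replacements that produce it. At most $\Delta_*/B^2\le L/B$ buckets contain replacements of total cost more than $B^2$. By (N2), every other bucket has
$$|U_\beta|\le s+B^6\le q'/B.$$
Thus a uniform bucket–tag pair passes the decoder's check with probability at most $2/B$.

The inactive items are therefore accepted independently, each with probability at most $m(2/B)^{60}$. There are at most $3qN$ of them. By (1), the probability that at least $\Delta_*$ are accepted is at most
$$\left(\frac{3eqNm(2/B)^{60}}{\Delta_*}\right)^{\Delta_*}=\left(O\bigl(B^{9+\frac12+40-60}\bigr)\right)^{\Delta_*}\le B^{-10\Delta_*}.$$
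By (N3), there are at most $(4eq'N'/\Delta_*)^{\Delta_*}\le B^{9\Delta_*}$ choices of $\xi$. So (iv) fails with probability at most $B^{-\Delta_*}$.

The four failure probabilities sum to $\exp(-\Omega(N/B^{38}))$, which is within the claimed bound.

Now assume (i)–(iv), and let $\xi\in\mathcal N(y,\Delta_*)$. An active key can be rejected only if one of its balls was discarded or was written in a slot whose list was replaced. Each slot holds at most one ball, so at most $2\Delta_*$ active items are rejected.

Call $u$ *good* if $t_u$ is clean for $x_u$ and the accepted items at $u$ are exactly the active ones. For such $u$ we have $\mathrm{Dec}(\xi)_u=\{x_u\}$. At most $4\Delta_*$ coordinates are not good. At each of them, $\mathrm{Dec}(\xi)_u$ is a sumset whose cost is one plus the number of accepted items. By Lemma 4(a), this is at most $4$ plus the number of accepted inactive items at $u$. The total cost is at most $16\Delta_*+\Delta_*\le\Delta$. ∎

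### 4.4 Exact inseparability

Let $\mu_0,\mu_1$ be witnesses for $X_0,X_1$. By Markov's inequality, we can fix a table that satisfies Claim A and for which the inclusion in Claim B fails with probability $\exp(-\Omega(Bd'))$ when $x\sim\mu_b$, for both values of $b$. Define
$$Y_b=\{y:\mathrm{Dec}(\mathcal N(y,\Delta'))\subseteq\mathcal N(X_b,\Delta)\}.$$
Part 1 of the proposition holds by definition. It remains to show that $Y_0,Y_1$ are $d'$-inseparable.

Let $\nu_b$ be the distribution obtained by drawing $x\sim\mu_b$ and applying $(1/B)$-noise to $\mathrm{Enc}(x)$. By (1), the noise changes more than $\Delta'/4$ slots with probability at most $2^{-\Delta'/4}$. Since $2\Delta'=\Delta_*$, property (N1) gives
$$\nu_b(Y_b)\ge1-\eta \tag{3}$$
for some $\eta=\exp(-\Omega(Bd'))$.

Let $\chi$ be a character of $\mathbb Z_{q'}^{N'}$ that depends on fewer than $d'$ coordinates. Noise multiplies its expectation by a fixed factor in $[0,1]$. The witnesses $\mu_0,\mu_1$ agree on functions of degree $<d$. Hence Claim A gives
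$$|\mathbb E_{\nu_1}\chi-\mathbb E_{\nu_0}\chi|\le\eta, \tag{4}$$
after enlarging $\eta$ to another quantity of the same form.

Suppose that $P$ has degree $<d'$, is positive on $Y_1$, and is negative on $Y_0$. Normalize it so that $\|P\|_\infty=1$. Its Fourier coefficients have modulus at most $1$, so (4) gives
$$\mathbb E_{\nu_1}P-\mathbb E_{\nu_0}P\le(N'q')^{d'}\eta.$$
On the other hand, (3) and Lemma 3 give
$$\mathbb E_{\nu_1}P-\mathbb E_{\nu_0}P\ge\mathbb E_{\nu_1}|P|+\mathbb E_{\nu_0}|P|-4\eta\ge2(N'q'^2B)^{-d'}-4\eta.$$
Since $\log(N'q'^2B)=O(\sqrt B)$, these inequalities force $\eta\ge\exp(-O(\sqrt B\,d'))$. This is a contradiction for large $B$, and Proposition 5 follows. ∎

## 5. Iteration

**Theorem 6.** There is an absolute constant $c_0\ge8$ with the following property. Let $r$ be large, and let $\Gamma$ be an integer with $(\log r)^{c_0}\le\Gamma\le r^{1/40}$. Put
$$M=r\Gamma^9,\qquad d=r/\Gamma^{40}.$$
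There are $d$-inseparable sets $Z_0,Z_1\subseteq\{0,1\}^M$ and functions $T_1,\dots,T_r:\{0,1\}^M\to\{0,1\}$ such that:

1. If $z$ is within Hamming distance $r/\Gamma$ of $Z_b$, then $T_u(z)=b$ for all but at most $r\Gamma^{-1/4}$ indices $u$.
2. Each $T_u$ is a monotone DNF of width $(\log r/\log\Gamma)^{O(1)}$.
3. The map $(T_1,\dots,T_r)$ is a composition of $J=O(\log\log r)$ layers, each with $r^{O(1)}$ output bits. In the $j$th layer from the output, each bit is a DNF of width at most $180$ with $r^{O(1.02^{-j})}$ terms.

*Proof.* Starting from $\Gamma$, apply $B\mapsto\lfloor B^{41/40}\rfloor$ until $B^{41}\ge r$ first holds. List the resulting numbers in decreasing order as $B_1>\dots>B_J=\Gamma$. Then
$$B_1^{40}\le r\le B_1^{41},\qquad B_{j+1}^{1.02}\le B_j\le B_{j+1}^{41/40}.$$
Consequently $J=O(\log(\log r/\log\Gamma))=O(\log\log r)$. Choose $c_0$ so that $(40\cdot3600)^J\le\Gamma^{1/4}$.

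Start with
$$N_0=r,\qquad q_0=2,\qquad\Delta_0=r\Gamma^{-1/4},\qquad X_b^0=\{(b,\dots,b)\}.$$
For $j=1,\dots,J$, apply Proposition 5 with $B=B_j$. This produces parameters $N_j,q_j,\Delta_j$, sets $X_b^j$, and a decoder $\mathrm{Dec}_j$. The hypotheses hold at every step:

- *Length.* We have $B_j^{40}\le r\le N_{j-1}\le r\Gamma^{1/4}\le2^{\sqrt\Gamma}$.
- *Alphabet.* We have $q_0=2$, and $q_{j-1}=B_{j-1}^8\le B_j^9$ for $j>1$.
- *Tolerance.* We have $1\le N_{j-1}/\Delta_{j-1}\le(40\cdot3600)^J\Gamma^{1/4}\le\sqrt\Gamma$.
- *Degree.* For $j=1$, functions of degree $<r/B_1^{41}\le1$ are constant. For $j>1$, the previous step gives inseparability at degree $N_{j-1}/B_{j-1}^{40}\ge N_{j-1}/B_j^{41}$.

The final sets $X_0^J,X_1^J$ are $d$-inseparable. Identify a list vector at level $J$ with its $N_J\Gamma^8\le M$ bits, and add unused coordinates to reach length $M$. Let $Z_b$ consist of the bit strings of $(\{x_1\},\dots,\{x_{N_J}\})$ for $x\in X_b^J$, with the unused coordinates set to zero. Each bit depends on at most one symbol, so $Z_0,Z_1$ are $d$-inseparable.

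Define
$$T_u(z)=\bigl[\,1\in(\mathrm{Dec}_1\circ\dots\circ\mathrm{Dec}_J(z))_u\,\bigr].$$
Part 2 holds because the width is at most $180^J$. Part 3 holds because $\log B_j\le1.02^{-(j-1)}\log r$.

For part 1, flipping $h\ge1$ bits of a singleton list gives a list $A=A+\{0\}+\{0\}$ of cost at most $4+h\le5h$. Since $5r/\Gamma\le\Delta_J$, any $z$ as in part 1 represents an element of $\mathcal N(X_b^J,\Delta_J)$. The composed decoder maps it into $\mathcal N(X_b^0,\Delta_0)$, where all but at most $\Delta_0$ lists equal $\{b\}$. ∎

Call $f:\{0,1\}^M\to\{0,1\}$ *admissible* if $f(z)=b$ whenever $T_u(z)=b$ for all but at most $r\Gamma^{-1/4}$ indices $u$. Every admissible $f$ equals $b$ on $Z_b$, and therefore has threshold degree at least $d$.

**Lemma 7.** Some admissible function is an AND of $r^{O(\log r/\log\Gamma)}$ monotone DNFs of width $(\log r/\log\Gamma)^{O(1)}$.

*Proof.* We use Lautemann's shifting argument [Lau83]. Index the $T_u$ by $\mathbb Z_r$, and let $c=\lfloor4\log r/\log\Gamma\rfloor+1$. Define
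$$f=\bigwedge_{s\in\mathbb Z_r^c}\ \bigvee_{u\in\mathbb Z_r}\ \bigwedge_{i=1}^cT_{u+s_i}.$$
For each $s$, the inner expression is a monotone DNF of the required width.

Suppose that at most a $\Gamma^{-1/4}$ fraction of the $T_u$ are false. For each $s$, a uniform $u$ falsifies the conjunction with probability at most $c\Gamma^{-1/4}<1$. Hence $f=1$.

Suppose that at most a $\Gamma^{-1/4}$ fraction are true. For uniform $s$, the expected number of $u$ satisfying the conjunction is at most $r\Gamma^{-c/4}<1$. Hence $f=0$. ∎

## 6. Sign-rank

We use Forster's theorem in the form proved in [FKL+01]. If every entry of a real $K\times K$ matrix $A$ has absolute value at least $1$, then every matrix with the same sign pattern has rank at least $K/\|A\|$. Here $\|A\|$ is the spectral norm.

**Lemma 8.** Let $f$ be admissible, let $Q_1,\dots,Q_M\in\mathbb F_2^{n\times n}$, and put $Q_S=\sum_{i\in S}Q_i$. The function $F(x,y)=f(x^{\mathsf T}Q_1y,\dots,x^{\mathsf T}Q_My)$ satisfies
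$$\operatorname{rk}_\pm(F)\ge\Bigl(M^{3d}\sum_{|S|\ge d}2^{-\operatorname{rank}(Q_S)/2}\Bigr)^{-1},$$
where the ranks on the right are over $\mathbb F_2$.

*Proof.* Put $\bar f=2f-1$. We first show that
$$\deg P<d\ \text{ and }\ \bar fP\le1\text{ everywhere}\quad\Longrightarrow\quad\|P\|_\infty\le4M^{2d}. \tag{5}$$

Apply $\Gamma^{-11}$-noise to witnesses for $Z_0,Z_1$, obtaining $\nu_0,\nu_1$, and let $\nu=(\nu_0+\nu_1)/2$. Averaging over noise does not increase degree, so $\mathbb E_{\nu_0}P=\mathbb E_{\nu_1}P$.

The expected number of resampled bits is $r/\Gamma^2$. By (1) and Theorem 6, we have $f=b$ under $\nu_b$ except with probability at most $\eta=2^{-r/\Gamma}=2^{-\Gamma^{39}d}$. Hence
$$|\mathbb E_\nu[\bar fP]|\le2\eta\|P\|_\infty.$$
The hypothesis $\bar fP\le1$ implies $|P|\le2-\bar fP$. Since $4M\Gamma^{11}\le M^2$, Lemma 3 gives
$$\|P\|_\infty\le M^{2d}\bigl(2+2\eta\|P\|_\infty\bigr).$$
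As $2\eta M^{2d}\le1/2$, this proves (5).

From now on, expectations are uniform over $\{0,1\}^M$. The linear program
$$\max\{-\mathbb E[\bar fP]:\ \deg P<d,\ \bar fP\le1\}$$
is feasible, and by (5) its value is at most $4M^{2d}$. By duality, there is a function $w\ge0$ with $\mathbb E\,w\le4M^{2d}$ such that $\mathbb E[w\bar fP]=-\mathbb E[\bar fP]$ for all $P$ of degree $<d$.

Set $\psi=\bar f\,(1+w)$. Then $\bar f\psi\ge1$ everywhere, and $\hat\psi(S)=0$ for $|S|<d$. All Fourier coefficients satisfy $|\hat\psi(S)|\le\mathbb E|\psi|\le M^{3d}$.

The matrix
$$A_{x,y}=\psi(x^{\mathsf T}Q_1y,\dots,x^{\mathsf T}Q_My)=\sum_{|S|\ge d}\hat\psi(S)\,(-1)^{x^{\mathsf T}Q_Sy}$$
has the sign pattern of $F$, and its entries have absolute value at least $1$. If $Q$ has rank $k$, then after permuting rows and columns, $[(-1)^{x^{\mathsf T}Qy}]$ is the tensor product of a Hadamard matrix of order $2^k$ and an all-ones matrix of order $2^{n-k}$. Its norm is $2^{n-k/2}$. The triangle inequality and Forster's theorem complete the proof. ∎

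## 7. Proofs of the main theorems

In both proofs we choose $\Gamma$ and apply Theorem 6 with $r=\lfloor n/\Gamma^{10}\rfloor$. Then
$$M\le\frac n\Gamma,\qquad\frac n{2\Gamma^{50}}\le d\le\frac n{\Gamma^{50}}.$$
We add unused variables when needed to reach length $n$.

### Proof of Theorem 1

Take $\Gamma=\lfloor n^{\delta/100}\rfloor$. For large $n$, the hypotheses of Theorem 6 hold, $d\ge n^{1-\delta}$, and $\log r/\log\Gamma=O(1/\delta)$.

The function $f$ of Lemma 7 is an AND of $n^{O_\delta(1)}$ monotone DNFs of width $O_\delta(1)$. It has polynomial size and threshold degree at least $d$. This proves part 1.

For part 2, let $\ell=\lceil12\log M\rceil$, so that $M\ell\le n$. Let the forms $x^{\mathsf T}Q_iy$ be inner products on $M$ disjoint blocks of $\ell$ coordinates. Then $\operatorname{rank}(Q_S)=\ell|S|$, and
$$\sum_{|S|\ge d}2^{-\ell|S|/2}\le\sum_{j\ge d}M^jM^{-6j}\le2M^{-5d}.$$
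Lemma 8 gives $\operatorname{rk}_\pm(F)\ge M^{2d}/2\ge2^d$.

After this substitution, each bottom conjunction of $f$ is a function of $O_\delta(\log n)$ input bits. Write it as a DNF and merge it with the OR gate above. The result has depth three, polynomial size, and bottom fan-in $O_\delta(\log n)$. ∎

### Proof of Theorem 2

Take $\Gamma=\lceil(\log n)^{c_0}\rceil$, so that $d\ge n/\operatorname{polylog}n$. Let $f_0$ be any admissible function. We remove the remaining polylogarithmic factor by composing $f_0$ with sparse linear or bilinear forms.

We use the following fact twice. For $\theta\le1/2$, the XOR of at least $d$ independent $\mathrm{Bernoulli}(\theta)$ bits is a Bernoulli bit with parameter in
$$\bigl[\tfrac12(1-e^{-2\theta d}),\ \tfrac12\bigr]. \tag{6}$$

**Threshold degree.** Choose $a_1,\dots,a_M\in\mathbb F_2^{n-M}$ with independent $\mathrm{Bernoulli}(\Gamma/d)$ entries. By (1), with probability $1-o(1)$ they all have weight at most $12\Gamma^{51}$.

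If $|S|\ge d$, then by (6) the expected weight of $\sum_{i\in S}a_i$ is at least $n/2-n/\log n$. By Hoeffding's inequality, its weight is less than
$$D:=n/2-2n/\log n$$
with probability at most $\exp(-2n/\log^2n)$. There are at most $2^{n/\Gamma}$ sets $S$. So we can fix sparse $a_i$ for which all these sums have weight at least $D$.

Define a surjective linear map $\Phi:\mathbb F_2^M\times\mathbb F_2^{n-M}\to\mathbb F_2^M$ by
$$\Phi(x',x'')_i=x'_i+\langle a_i,x''\rangle.$$
Let $\mu_0,\mu_1$ be witnesses for $Z_0,Z_1$. Let $\tilde\mu_b$ be the distribution of a uniform preimage of $z\sim\mu_b$.

Consider a parity of fewer than $D$ input bits. If it is not a sum of coordinates of $\Phi$, it is unbiased on every fibre of $\Phi$. Otherwise it is a sum of fewer than $d$ coordinates of $\Phi$, by the choice of the $a_i$. In both cases it has the same expectation under $\tilde\mu_0$ and $\tilde\mu_1$. These distributions therefore agree on all polynomials of degree $<D$.

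The function $f=f_0\circ\Phi$ equals $b$ on the support of $\tilde\mu_b$. Hence $\deg_\pm(f)\ge D=(\frac12-o(1))n$.

**The DNF.** By averaging over $u$, some $T_u\circ\Phi$ has expectations under $\tilde\mu_1$ and $\tilde\mu_0$ that differ by at least $1-2\Gamma^{-1/4}>2/3$. Its approximate degree is therefore at least $D$. Every coordinate of $\Phi$ reads $\operatorname{polylog}n$ bits, so $T_u\circ\Phi$ is a DNF of polylogarithmic width.

**Sign-rank.** Choose $Q_1,\dots,Q_M\in\mathbb F_2^{n\times n}$ with independent $\mathrm{Bernoulli}(\Gamma/(nd))$ entries. By (1), with probability $1-o(1)$ each has at most $12\Gamma^{51}$ nonzero entries.

Fix $S$ with $|S|\ge d$. By (6), the entries of $Q_S$ are independent Bernoulli bits with a common parameter $p\in[\Gamma/(2n),1/2]$. Put $k=\lceil n/\log n\rceil$.

A row of $Q_S$ lies in a fixed subspace of codimension at least $k$ with probability at most $(1-p)^k$. This is because, in such a subspace, some $k$ coordinates are determined by the others. If $\operatorname{rank}(Q_S)\le n-k$, then some $k$ rows lie in the span of the other $n-k$. Thus
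$$\Pr[\operatorname{rank}(Q_S)\le n-k]\le2^n(1-p)^{k^2}\le2^n\exp\Bigl(-\frac{\Gamma n}{2\log^2n}\Bigr)\le2^{-2n}.$$

By a union bound, we can fix sparse $Q_i$ with $\operatorname{rank}(Q_S)>n-k$ for all $|S|\ge d$. Lemma 8, applied to $f_0$, gives a function $F$ with
$$\operatorname{rk}_\pm(F)\ge2^{(n-k)/2-M}M^{-3d}=2^{(\frac12-o(1))n}.$$

**Class (a).** Take $f_0$ from Lemma 7. In both $f$ and $F$, each input of $f_0$ is replaced by a function of $\operatorname{polylog}n$ bits. The result is an AND of $2^{O(\log^2n)}$ DNFs of polylogarithmic width.

**Classes (b) and (c).** Ajtai [Ajt83] proved that some polynomial-size constant-depth circuit outputs $b$ whenever at least three quarters of its inputs equal $b$. Apply it to $(T_1,\dots,T_r)$ to obtain an admissible $f_0$.

The linear and bilinear forms at the bottom are parities of $\operatorname{polylog}n$ bits or products of two bits. They have polynomial-size constant-depth circuits, obtained from a constant-height tree of parities on $\log n$ bits. It remains to implement the $J$ layers of Theorem 6.

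Merging layers $j,\dots,j+i-1$ gives DNFs whose number of terms is
$$n^{O(1.02^{-j}(1+180+\dots+180^{i-1}))}=n^{O(180^i\,1.02^{-j})}.$$
Define $\gamma>0$ by $180^\gamma=1.02$, and fix an integer $h\ge1$. Partition the layers into consecutive groups, where the group starting at layer $j$ contains $h+\lfloor\gamma j\rfloor$ layers, or all remaining layers if there are fewer.

Each group then has depth two and size $n^{O(180^h)}$. The second group starts after layer $h$, and each starting index is at least $1+\gamma$ times the previous one. There are therefore $O(\log(2+J/h))$ groups.

Taking $h=1$ gives polynomial size and depth $O(\log\log\log n)$, which proves (c). Taking $h=\lfloor(\varepsilon/2)\log_{180}\log n\rfloor$ gives depth $O(\log(2/\varepsilon))$ and size at most $n^{(\log n)^\varepsilon}$ for large $n$, which proves (b). ∎
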